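\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
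\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[The logarithmic Green--Griffiths--Lang conjecture in optimal degree]
{Nef derivations. Application to the logarithmic Green--Griffiths--Lang conjecture in optimal degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(N\geq 166\) and \(d\geq N+2\). We prove that for almost every hypersurface of degree \(d\) in \(\PP^N\), all the entire curves of the complement lie in one proper algebraic subset. This is the logarithmic Green--Griffiths--Lang conjecture for these complements, in the whole range of degrees where they are of log general type. In every dimension, we obtain the same conclusion for \(d\geq N+\sqrt{2N}\).

The proof has two parts. We first show, with a foliation on a jet space and a quantitative Sard theorem, that entire curves in almost every complement deform with the hypersurface, in a numerical sense. We then show that such deformations are incompatible with Zariski density, by a bend-and-break argument on an auxiliary variety of non-negative logarithmic Kodaira dimension.
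\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Borel, an entire curve in \(\PP^N\) that omits \(N+2\) hyperplanes in general position lies in a hyperplane. The integer \(N+2\) is the least degree of a hypersurface \(H\) for which \(K_{\PP^N}+H\) is big. The logarithmic Green--Griffiths--Lang conjecture predicts that algebraic degeneracy depends only on this fact:
\begin{center}
if \(H\subset\PP^N\) is smooth of degree \(d\geq N+2\), then the entire curves of \(\PP^N\setminus H\) lie in a proper algebraic subset.
\end{center}

Wronskians prove Borel's theorem. They also prove degeneracy results in Fermat hypersurfaces, as in \cite{Ete}, where maps of rank \(p\) are treated in degree greater than \((N+1)(N-p)\). For smooth \(H\) and \(N=2\), the conjecture was recently proved by Guo, Hou and Xie \cite{GHX1}. In higher dimension, the known results concern generic hypersurfaces of larger degree. Darondeau \cite{Dar} proved the conjecture for general \(H\) of degree \(d\geq(5N)^2N^N\). See \cite{BD} for hyperbolicity, and \cite{BK} for polynomial bounds in the compact case. Guo, Hou and Xie showed that the complement of almost every hypersurface of degree \(d\geq 2N+1\) is hyperbolic (see \cite[\S1]{GHX2}). For \(d\leq 2N\) the complement contains entire curves \cite{Zai}, so that one can no longer reduce to Brody curves.

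For a form \(F\), write \(H_F=\{F=0\}\). Our main result reaches the conjectured degree.

\begin{main}[Main Theorem I]
Let \(N\geq166\) and \(d\geq N+2\). For Lebesgue-almost every form \(F\) of degree \(d\), there is a proper algebraic subset of \(\PP^N\) containing the image of every non-constant holomorphic map \(\C\to\PP^N\setminus H_F\).
\end{main}

No growth condition is imposed on the curves. The same subset contains the image of every non-constant holomorphic map \(\C^p\to\PP^N\setminus H_F\). In small dimension, a part of the proof gives the following.

\begin{main}[Main Theorem II]
The same conclusion holds for every \(N\geq2\) and every \(d\geq N+2\) such that \(\binom{d-N+1}{2}>N\), in particular for \(d\geq N+\sqrt{2N}\).
\end{main}

We do not reach the degree \(N+2\) when \(3\leq N\leq165\). We do not show that the exceptional set of forms is algebraic, and we do not treat compact hypersurfaces.

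Both theorems follow from two statements about one object, which we call a \textsl{flat curve} (Definition~\ref{def: flat}). It is a numerical substitute for a Zariski dense family of curves which follow every deformation of \(F\) without changing their moduli. Theorem~\ref{thm: transfer} says that, for almost every \(F\), a Zariski dense set of entire curves gives a flat curve. Theorem~\ref{thm: algebraic} says that flat curves do not exist.

The idea behind the second statement is simple. Realize \(\PP^N\setminus H_F\) as a hyperplane section of a variety \(Y\) of non-negative logarithmic Kodaira dimension. If a fixed curve maps to all nearby sections, then it has more deformations in \(Y\) than \(Y\) has dimensions, and bend-and-break gives a contradiction. The same count is less favourable for curves which span a small linear space, and this is the source of the bound \(166\).

The variational method goes back to Clemens, Ein and Voisin \cite{Voi}. Viewing a hypersurface as a linear section of a larger one is an idea of Riedl and Yang \cite{RY}. Our slopes are a form of those of Chen and Moriwaki \cite{CM}. Section~\ref{sse: wronskians} adapts the algebraicity criterion of Bost, Bogomolov--McQuillan and Campana--P\u{a}un \cite{Bos,BM,CP19}, and uses Wronskians along a foliation as in \cite{Ete}. Appendix~\ref{app: jets} builds on Demailly's probabilistic estimates for jet differentials \cite{Dem}; an inequality of the same type is used for surfaces in \cite[\S2]{GHX2}. Appendix~\ref{app: sard} is in the spirit of Yomdin's Sard theorem \cite{Yom}, and Lemma~\ref{lemma: taut} is a variant of McQuillan's tautological inequality \cite{McQ}.

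\subsubsection*{Plan of the paper}\mbox{}

Section~\ref{se: fields} introduces fields with a degree and their nef derivations.

Section~\ref{se: algebraic} proves that flat curves do not exist.

Section~\ref{se: analytic} constructs a flat curve from entire curves, which completes the proof of the Main Theorems.

Appendix~\ref{app: jets} proves an inequality on jet spaces used in Section~\ref{se: fields}.

Appendix~\ref{app: sard} proves the Sard theorem used in Section~\ref{se: analytic}.

\begin{con}
We put \(\kk=\overline{\mathbb{Q}}\subset\C\). The space of forms of degree \(e\) is denoted by \(V_e\), and the logarithmic Kodaira dimension by \(\bar\kappa\). The value of a constant \(C\) may change from line to line.
\end{con}

\section{Nef derivations}\label{se: fields}

\subsection{Fields with a degree}
Let \(K\) be a countable extension of \(\kk\). A \textsl{model} is a smooth projective \(\kk\)-variety \(Z\) with an inclusion \(\kk(Z)\subset K\). Models form a directed system.

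\begin{definition}
A \textsl{degree} on \(K\) is a family of homomorphisms \(\deg\colon\Pic(Z)\to\R\) which are compatible with pull-backs and non-negative on effective divisors. An element \(g\in K\) is \textsl{small} if \(\deg g^*\cO_{\PP^1}(1)=0\).
\end{definition}

By the usual properties of heights, the small elements form a subfield \(K_s\), which is algebraically closed in \(K\).

A \textsl{bundle} is a vector bundle on some model, identified with its pull-backs. We use the same letter for its generic fibre tensored with \(K\). Every \(K\)-subspace is a subbundle on a high enough model. Thus subspaces and quotients are bundles, and have a degree and a slope. A subspace of the trivial bundle \(K^n\) has degree \(\leq0\), with equality if and only if it is defined over \(K_s\).

A \textsl{morphism} of bundles is a \(K\)-linear map which is regular outside a divisor of degree \(0\) on some model. A bijective morphism \(E\to E'\) gives \(\deg E\leq\deg E'\), and in case of equality its inverse is a morphism.

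Write \(E\geq c\) if all non-zero quotients of \(E\) have slope \(\geq c\), and call \(E\) \textsl{nef} if \(E\geq0\). This property passes to images, sums and extensions, so \(E\) has a largest subspace \(E^{\geq c}\) satisfying it. Every non-zero subspace of \(E/E^{\geq c}\) has slope \(<c\), since a subspace of minimal dimension with slope \(\geq c\) is \(\geq c\).

\begin{lemma}\label{lemma: slopes}
\textup{(i)} If \(E\geq c\) and \(E'\geq c'\), then \(E\otimes E'\geq c+c'\).

\textup{(ii)} Let \(E\) be nef, and let \(u\colon E\to E'\) be a morphism whose image has degree \(\leq\eps\). Then every quotient of \(\ker u\) has degree \(\geq-\eps\). If \(E'\) is trivial, then \(\ker u\) is nef and \(u(E)\) is defined over \(K_s\).
\end{lemma}

\begin{proof}
On each model, \(\deg\) is a movable class \cite{BDPP}. For such a class, minimal slopes add under tensor products \cite[\S4]{GKP}, which gives (i). For (ii), we have \(\deg\ker u\geq\deg E-\eps\), while every subspace of \(E\) has degree \(\leq\deg E\).
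\end{proof}

\subsection{Wronskians and positive derivations}\label{sse: wronskians}
Let \(k'\subset K_s\) be finitely generated. Let \(Y\) be a smooth quasi-projective \(k'\)-variety, and let \(y\in Y(K)\) be generic over \(k'\). Compactify \(Y\) and spread it out over a model of \(k'\). We use only models \(Z\) which dominate the resulting variety, and on which the reduced preimage \(\Delta_Z\) of the boundary has simple normal crossings. We write \(T_Z\) and \(\Omega_Z\) for the \emph{logarithmic} tangent and cotangent bundles. Adding components of degree \(0\) to \(\Delta_Z\) does not change these bundles up to isomorphism.

For \(c\geq0\), put
\[
\cD^c=\{\partial\in\Der(K/\kk)\ :\ \partial|_{\kk(Z)}\in T_Z^{\geq c}\text{ for every }Z\},\qquad \cD=\cD^0 .
\]
The elements of \(\cD\) are the \textsl{nef derivations}. For a space \(\cG\) of derivations, denote by \(\cG_Z\) its image in \(T_Z\). As \(Z'\) grows, the images of \(T_{Z'}^{\geq c}\) in \(T_Z\) stabilize. By the Mittag-Leffler argument their limit is \(\cD^c_Z\), so \(\cD^c_Z\geq c\).

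The space \(\cD^c\) is a Lie algebra. Indeed, let \(\cD^c_Z\) be a subbundle on \(Z'\). For a form \(\eta\) annihilating it, we have \(\eta([\partial,\partial'])=-d\eta(\partial,\partial')\). So the bracket induces a morphism \(\cD^c_{Z'}\otimes\cD^c_{Z'}\to T_Z/\cD^c_Z\), and its image is \(\geq2c\geq c\).

We use the following theorem (\cite[Theorem 2.11]{CP15}, \cite[\S3]{CP19}). Let \((Z,\Delta)\) be projective and log smooth, and let \(Z\to Z'\) be a surjective morphism whose general fibre \(R\) satisfies \(\bar\kappa(R\setminus\Delta)\geq0\). Then the dual of the determinant of \(T_{Z/Z'}\cap T_Z(-\log\Delta)\) is pseudo-effective.

\begin{proposition}\label{prop: positive}
If \(\bar\kappa(Y)\geq0\) and \(c>0\), then \(\cD^c\) annihilates \(k'(y)\).
\end{proposition}

\begin{proof}
Put \(\cG=\cD^c\). It annihilates \(K_s\), because \(c>0\). Let \(r\) be the rank of its image in the tangent space of \(Y\), and let \(k''\) be its field of constants. Let \(A\) be very ample on the compactification of \(Y\), and let \(\sigma_1,\dots,\sigma_n\) be a \(k'\)-basis of \(H^0(A^D)\), viewed as functions. Filter \(K^n\) by
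\[
E_i=\Big\{(a_l)\ :\ \sum_l a_l\,\partial_1\cdots\partial_j\sigma_l=0\ \text{ for all }j<i\text{ and }\partial_1,\dots,\partial_j\in\cG\Big\}.
\]
On \(E_i\), the sum with \(j=i\) is multilinear and symmetric in the derivations, as \(\cG\) is a Lie algebra. It therefore depends only on their images in the tangent space of \(Y\). Hence \(E_i/E_{i+1}\) has rank \(r_i\leq(i+1)^{r-1}\).

Choose models \(Z_0,Z_1,\dots\) such that \(\cG_{Z_j}\) is a subbundle on \(Z_{j+1}\). Its local generators send regular functions on \(Z_j\) to regular functions on \(Z_{j+1}\). We obtain an injective morphism
\[
E_i/E_{i+1}\longrightarrow A^D\otimes(\cG_{Z_0}\otimes\dots\otimes\cG_{Z_{i-1}})^* .
\]
The quotient \(K^n/E_\infty\) has degree \(\geq0\), so \(\sum r_i(D\deg A-ci)\geq0\). It follows that \(\sum r_i=O(D^r)\).

The space \(E_\infty\) is stable under \(\cG\), hence defined over \(k''\). Thus the \(\sigma_l\) span a \(k''\)-space of dimension \(O(D^r)\), and \(k''(y)\) has transcendence degree \(r\) over \(k''\). So, on some model \(Z\), the space \(\cG_Z\) is the tangent space of a fibration. Its fibres are birational to subvarieties covering \(Y\), and therefore have \(\bar\kappa\geq0\). The quoted theorem gives \(cr\leq\deg\cG_Z\leq0\), so \(r=0\).
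\end{proof}

Here is the form of bend-and-break that we need.

\begin{corollary}\label{cor: break}
Suppose that \(\bar\kappa(Y)\geq0\). Let \(\cG=\{\partial\in\cD:\partial k'=0\}\) and \(g\in K_s^n\). Then the subspace \(\{\partial g:\partial\in\cG,\ \partial y=0\}\) of \(K^n\) is defined over \(K_s\).
\end{corollary}

\begin{proof}
The space \(\cG\) is a Lie algebra, and each \(\cG_Z\) is nef by Lemma~\ref{lemma: slopes}. Choose \(t_1,\dots,t_r\in k'(y)\) and \(\partial_1,\dots,\partial_r\in\cG\) such that \(\partial_it_j=\delta_{ij}\) and the \(\partial_i\) span the image of \(\cG\) in the tangent space of \(Y\). Let \(L\) be generated over \(k'\) by the coordinates of \(y\) and their iterated derivatives under the \(\partial_i\).

The space \(\cG_0=\{\partial\in\cG:\partial y=0\}\) consists of the elements of \(\cG\) which annihilate the \(t_j\). It is therefore stable under brackets with the \(\partial_i\), and so it annihilates \(L\). Thus \(\cG\) restricts to a space of derivations of \(L\), of dimension \(r\) and defined over \(L\).

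For an \(L\)-subspace \(E\) of this space, let \(d(E)\) be the infimum of the degrees of \(E\) on the models of \(L\). Suppose that \(d(\cG)>cr\) for some \(c>0\). Take \(E\) of minimal dimension with \(d(E)>c\dim E\). The degrees of quotients of \(E\) decrease as the model grows, so \(E\geq c\) on every model of \(L\). This contradicts Proposition~\ref{prop: positive} for the field \(L\).

Hence \(d(\cG)=0\). By Lemma~\ref{lemma: slopes}, for every \(\eps>0\) there is a model on which all quotients of \(\cG_0\) have degree \(\geq-\eps\). So the image of \(\cG_0\) in \(K^n\) has degree \(0\).
\end{proof}

\subsection{Positive forms are torsion}\label{sse: torsion}
From now on, \((F,x)\in V_d(K_s)\times\PP^N(K)\) is generic over \(\kk\), with \(d\geq N+2\). The boundary is the one given by \(Y=\PP^N\setminus H_F\) over \(\kk(F)\).

A derivation \(\delta\) of \(K\) is \textsl{bounded} if it defines a morphism \(\cO\to T_Z\) for every \(Z\). It is then nef, and it preserves \(K_s\). The Lie derivative, again written \(\delta\), makes \(\Omega_{K/\kk}\) a module over the ring of operators \(K[\delta]\).

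\begin{proposition}\label{prop: torsion}
Let \(\delta\) be bounded, with \(\delta F=0\), and let \(K\) be differentially algebraic over the differential field generated by \(F\) and \(x\). If all non-zero quotients of a subspace \(E\subset\Omega_Z\) have positive degree, then \(E\) consists of torsion elements.
\end{proposition}

The proof uses the following construction. Let \(E\subset U\subset\Omega_Z\). The elements \(e\in E\) such that \(\delta^je\in\sum_{i<j}\delta^iE\) for some \(j\) form a subspace. Let \(Q(E)\) be the quotient of \(E\) by this subspace. Its dimension is the rank of the module \(K[\delta]E\). Define a quotient \(Q(U/E)\) of \(U/E\) in the same way, working modulo \(K[\delta]E\).

\begin{proposition}\label{prop: jets}
Let \(\delta\) and \(K\) be as above. If \(U\) contains the differentials of \(F\) and \(x\), then \(\deg Q(E)+\deg Q(U/E)\leq0\).
\end{proposition}

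This is proved in Appendix~\ref{app: jets}.

\begin{proof}[Proof of Proposition~\ref{prop: torsion}]
Let \(c>0\). By Proposition~\ref{prop: positive}, there is a model \(Z'\) over \(Z\) such that the annihilator \(U\) of \(T_{Z'}^{\geq c}\) contains the differentials of \(F\) and \(x\). We have \(U\geq-c\) and \(E\subset U\). The degree of \(Q(E)\) does not decrease from \(Z\) to \(Z'\), and \(\dim Q(U/E)\leq N\). So \(\deg Q(E)\leq Nc\) on \(Z\), for every \(c>0\). Hence \(Q(E)=0\).
\end{proof}

\section{Flat curves in complements of hypersurfaces}\label{se: algebraic}

This section is purely algebraic. We define flat curves, give three restrictions on them, and show that these restrictions are incompatible.

\subsection{Statement}

\begin{definition}\label{def: flat}
A \textsl{flat curve} of type \((N,d)\) consists of a field \(K\) with a degree, a point \((F,x)\) as in Section~\ref{sse: torsion}, and a bounded derivation \(\delta\), such that:
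\begin{enumerate}
\item \(\deg x^*\cO(1)=1\);
\item \(\delta F=0\), and every element annihilated by \(\delta\) is small;
\item the map \(\cD\to V_d(K)\), \(\partial\mapsto\partial F\), is surjective.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm: algebraic}
Let \(d\geq N+2\). If \(N\geq166\), or if \(\binom{d-N+1}{2}>N\), then there is no flat curve of type \((N,d)\).
\end{theorem}

Suppose given a flat curve. Let \(S\subset\PP^N\) be the Zariski closure of \(x\) over \(K_s\). It is geometrically integral, of dimension \(s\geq1\). Let \(I\) be its ideal and \(h\) its Hilbert function. Let \(\lambda\) be the dimension of its linear span, and put \(j=N-\lambda\). After permuting coordinates, the span has equations
\[
x_{\lambda+i}=\ell_i(x_0,\dots,x_\lambda)\qquad(1\leq i\leq j),
\]
with coefficients in \(K_s\).

\begin{lemma}\label{lemma: dim}
We have \(s\geq2\).
\end{lemma}

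\begin{proof}
Suppose that \(S\) is a curve. Let \(\tilde S\) be its normalization and \(\Sigma\) the reduced preimage of \(H_F\). The curve passes through the generic point of a variety of log general type, so \(T_{\tilde S}(-\Sigma)\) is negative. The Kodaira--Spencer class of \(\delta|_{K_s}\) defines an extension
\[
0\to T_{\tilde S}(-\Sigma)\to\mathcal{E}\to\cO\to0
\]
on \(\tilde S\), and \(\delta\) gives a non-zero morphism \(\cO\to x^*\mathcal{E}\). If the extension were not split, \(\mathcal{E}^*\) would be ample, and there would be no such morphism. So it splits. The splitting equals \(\delta\), since there is no non-zero morphism \(\cO\to x^*T_{\tilde S}(-\Sigma)\).

Therefore, after a finite extension of \(K_s\), the pair \((\tilde S,\Sigma)\) comes from a pair over the constants of \(\delta\), and \(\delta\) annihilates the functions on the latter. These functions are algebraic over the constants of \(\delta\) in \(K\), but not over \(K_s\). This contradicts condition (2).
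\end{proof}

\subsection{An auxiliary variety}
Let \(x'\) be either \(x\), or, when \(j\geq1\), its projection \((x_0:\dots:x_{N-1})\). We also write \(I\) for the ideal of \(x'\) over \(K_s\); its Hilbert function is \(h\). Let \(W\) be a projective variety over \(K_s\) containing \(x'\), with a resolution \(\tilde W\) which is an isomorphism at \(x'\). Let \(G\) be a form of degree \(d\) over \(K_s\) with \(G(x')=F(x)\).

Fix \(\kappa\geq1\) with \(d-\kappa>\dim W\), and a general form \(P\in V_{d-\kappa}(\kk)\). Using a complement of \(PV_\kappa\) in \(V_d\) defined over \(\kk\), write \(G=G_0+gP\). Let \(k'\) be generated by the coefficients of \(G_0\) and the field of definition of \(W\). In the total space of \(\cO_{\tilde W}(\kappa)\), with fibre coordinate \(u\), put
\[
Y=\{G_0+uP\neq0\},\qquad y=(x',g(x'))\in Y(K).
\]

\begin{lemma}\label{lemma: aux}
Suppose that \(y\) is generic over \(k'\). If \(\partial\in\cD\) satisfies \(\partial k'=0\) and \(\partial y=0\), then \(\partial g\in I\otimes K\). In particular, the classes \(\partial g\bmod I\), for \(\partial\in\cD\) with \(\partial k'=0\), form a space of dimension at most \(\dim W+1\).
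\end{lemma}

\begin{proof}
As \(d-\kappa>\dim W\), Kawamata--Viehweg vanishing gives a non-zero section \(\omega\) of \(K_{\tilde W}(d-\kappa)\). Put \(\Phi=G_0+uP\). The form \(\omega\wedge du/\Phi\) is regular on \(Y\). On the open set \(\{P\neq0\}\) it equals \((\omega/P)\wedge d\Phi/\Phi\), which is logarithmic. Hence \(\bar\kappa(Y)\geq0\).

We have \(\Phi(y)=F(x)\), and the divisor \(u=\infty\) has degree \(0\) because \(g\) is small. So \(Y\) defines the same nef derivations as \(\PP^N\setminus H_F\). By Corollary~\ref{cor: break}, the forms \(\partial g\) in the statement make up a space defined over \(K_s\). They vanish at \(x'\), since \(\partial y=0\). Hence they lie in \(I\otimes K\).
\end{proof}

\begin{proposition}\label{prop: first}
We have \(h(d-N-1)\leq N\). In particular, \(j\geq1\).
\end{proposition}

\begin{proof}
Take \(W=\PP^N\), \(G=F\) and \(\kappa=d-N-1\). Then \(y\) is generic. By condition (3) and Lemma~\ref{lemma: aux}, the space of vectors \(\partial y\) maps onto \(V_\kappa/I_\kappa\). The kernel contains \(\delta y\neq0\), and \(\dim Y=N+1\).
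\end{proof}

To apply Lemma~\ref{lemma: aux} on a hyperplane, we have to check that \(y\) is generic. Let \(M_e\subset V_e\) be the space of forms vanishing at a given point.

\begin{lemma}\label{lemma: green}
Consider forms in at most \(d\) variables, and a linear map \(\theta\colon M_d\to E\). If \(\theta(M_1Q)=E\) for some \(Q\in V_{d-1}\), then \(\theta(M_2P)=E\) for general \(P\in V_{d-2}\).
\end{lemma}

\begin{proof}
We may work over an algebraically closed field. For a line \(\varphi\) in \(E^*\), put
\[
A_\varphi=\{P:\varphi\theta(M_2P)=0\},\qquad B_\varphi=\{Q:\varphi\theta(M_1Q)=0\}.
\]
Suppose that the conclusion fails. Then there is a smooth stratum of such lines on which the \(A_\varphi\) and the \(B_\varphi\) form vector bundles \(A\) and \(B\), with \(A\to V_{d-2}\) dominant. Let \((\varphi,P)\) be a point where this map is a submersion, and let \(\ell\) be a general linear form.

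Multiplication by \(\ell\) sends \(A\) to \(B\). So the image of the differential of \(B\to V_{d-1}\) at \((\varphi,\ell P)\) contains \(\ell V_{d-2}+B_\varphi\). The space \(B_\varphi\) has codimension \(\leq d-1\) in \(V_{d-1}\). By Green's hyperplane restriction theorem \cite{Gre}, a subspace of \(V_e\) of codimension \(\leq e\) surjects onto \(V_e/\ell V_{e-1}\) for general \(\ell\). Thus \(B\to V_{d-1}\) is dominant, which contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{prop: second}
We have \(h(2)\leq N+\lambda+1\).
\end{proposition}

\begin{proof}
Take \(W=\PP^{N-1}\), \(G=F(x_0,\dots,x_{N-1},\ell_j)\) and \(\kappa=2\). Forms are taken in \(x_0,\dots,x_{N-1}\), and \(M_e\) refers to \(x'\). Let \(E\) be the quotient of \(V_d\oplus T_{x'}\PP^{N-1}\) by the space of all pairs \((\partial G,\partial x')\), where \(\partial\) is any derivation of \(K\).

Let \((F',v)\in V_d\oplus T_{x'}\PP^{N-1}\). As \((F,x)\) is generic, some derivation has \(\partial F=F'\) and \(\partial x'=v\), with \(\partial x\) tangent to the hyperplane \(x_N=\ell_j\). Then \(\partial\ell_j\in M_1\) and \(\partial G=F'+(\partial\ell_j)Q\), where \(Q\) is the restriction of \(\partial F/\partial x_N\) to that hyperplane. So \(M_1Q\) surjects onto \(E\). By Lemma~\ref{lemma: green}, so does \(M_2P\). This means that every tangent vector of \(Y\) at \(y\) comes from a derivation annihilating \(G_0\). Hence \(y\) is generic.

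A nef derivation with \(\partial F=g'P\) and \(\partial\ell_j=0\) annihilates \(k'\) and has \(\partial g=g'\). The condition \(\partial\ell_j=0\) has codimension at most \(\lambda+1\). Lemma~\ref{lemma: aux} now gives \(h(2)-(\lambda+1)\leq N\).
\end{proof}

\subsection{A bound on the codimension of the span}

\begin{proposition}\label{prop: third}
If \(h(\kappa)>(\lambda+1)j\), then \(j\leq\lambda+2\kappa\).
\end{proposition}

\begin{proof}
We may assume \(\kappa<d\). Forms are now taken in \(x_0,\dots,x_\lambda\), and \(M_e\) refers to \(x\). Every quotient of \(M_e\) has degree \(\geq-e\). Moreover \(M_e\geq-1\), because \(M_e\) is a sum of images of \(M_1\).

A logarithmic tangent vector at \((F,x)\) is the same as a pair \((\partial F,v)\), with \(v\in\cO(1)^{N+1}\) and \((\partial F)(x)+dF(v)=0\). For a derivation \(\partial\), the vector \(v\) is determined by its first \(\lambda+1\) entries and by the \(\partial\ell_i\). These data define a morphism
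\[
\cD_Z\to\cO(1)^{\lambda+1}\oplus V_1^{\,j}.
\]
Let \(E\) be the quotient of the target by the image of \(\{\partial F=0\}\). This image is nef by Lemma~\ref{lemma: slopes}. So \(E\) is nef, of degree \(\leq\lambda+1\).

The quotient \(\cD_Z/\{\partial F=0\}\) is nef and maps bijectively to a trivial bundle, by condition (3). We therefore get a morphism \(\varphi\colon V_d\to E\), and \(\varphi(F')\) determines \(F'(x)\). Let \(\pi\) be the composite of \(\varphi\) with the projection of \(E\) onto its quotient by the image of \(\cO(1)^{\lambda+1}\). The map \(\pi\) has rank \(\leq(\lambda+1)j\), and it is defined over \(K_s\) by Lemma~\ref{lemma: slopes}.

Choose \(P\in V_{d-\kappa}(\kk)\) such that \(\pi(V_\kappa P)\) has maximal dimension. By hypothesis, there is \(g\in V_\kappa(K_s)\) with \(\pi(gP)=0\) and \(g(x)\neq0\). By maximality of the rank,
\[
\pi(gV_{d-\kappa})\subset\pi(V_\kappa P)=\pi(M_\kappa P).
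\]
Put \(A=\varphi(M_\kappa P)\) and \(A'=A+\varphi(gM_{d-\kappa})\). Then \(\deg A\geq-\kappa\), while \(A'/A\) is \(\geq-1\) and has rank \(\leq\lambda+1\). So the nef bundle \(E/A'\) has degree \(\leq2\lambda+2+\kappa\). Multiplication by \(g\), followed by \(\varphi\), gives a non-zero morphism
\[
\cO(d-\kappa)=V_{d-\kappa}/M_{d-\kappa}\to E/A'.
\]
Hence \(d-\kappa\leq2\lambda+2+\kappa\). As \(d\geq\lambda+j+2\), the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: algebraic}}
By Lemma~\ref{lemma: dim}, \(h(\kappa)\geq\binom{\kappa+2}{2}\). Proposition~\ref{prop: first} thus settles the case \(\binom{d-N+1}{2}>N\). Assume now that \(N\geq166\), and let \(e=\deg S\). A general linear section of \(S\) of dimension \(0\) consists of \(e\geq\lambda-s+1\) points in linearly general position in \(\PP^{\lambda-s}\). Castelnuovo's argument gives
\[
h(\kappa)\geq(\lambda-1)\tbinom{\kappa+1}{2},\qquad
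h(2)\geq\min\big(e,2(\lambda-s)+1\big)+s(\lambda-s+1)+\tbinom{s+1}{2}.
\]

Since \(\lambda\geq2\), Proposition~\ref{prop: third} applies with \(\kappa=\lceil\sqrt{6j}\rceil\). If \(j\geq2\lambda-3\), it gives \(j<7+4\sqrt{6j}\). Then \(j\leq109\) and \(\lambda\leq56\), so \(N\leq165\). Hence \(j<2\lambda-3\), that is, \(\lambda-1>N/3\). Proposition~\ref{prop: second} now gives \(h(2)<4\lambda-2\). By the second inequality above, \(S\) is a surface of degree \(e\leq2\lambda-4\).

We claim that the field of definition of \(S\) has transcendence degree \(t\leq11N^2\). Let \(\mathcal{N}\) be the double dual of the normal sheaf of a resolution \(\tilde S\to\PP^N\). Then \(t\leq h^0(\mathcal{N})\). A general hyperplane section \(\Gamma\) of \(\tilde S\) has genus \(<e\), by Clifford's theorem. So \(\mathcal{N}(-1)|_\Gamma\) is globally generated of degree \(<4e\), and \(\mathcal{N}(-5)|_\Gamma\) has no section. Therefore
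\[
t\leq5h^0(\mathcal{N}|_\Gamma)\leq5\big((N+2)e+N\big)\leq11N^2 .
\]

Finally, take \(W=S\), \(G=F\) and \(\kappa=d-3\). By condition (3), the classes \(\partial g\bmod I\), for \(\partial\in\cD\) with \(\partial k'=0\), form a space of dimension at least
\[
h(d-3)-t>\tfrac N3\tbinom N2-11N^2>3 .
\]
In particular, some derivation of \(K_s\) annihilates \(k'\) and moves \(g\) modulo \(I\). It extends to \(K_s(x)\) with \(\partial x=0\), because \(S\) is defined over \(k'\). So \(g(x)\) is transcendental over \(k'(x)\), and \(y\) is generic. This contradicts Lemma~\ref{lemma: aux}. \qed

\section{Application to entire curves}\label{se: analytic}

We attach a foliation to a Zariski dense sequence of entire curves, and construct approximate Jacobi fields along these curves. We then define a degree on the field that they generate.

\subsection{Statement}
Together with Theorem~\ref{thm: algebraic}, the following result proves both Main Theorems.

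\begin{theorem}\label{thm: transfer}
Let \(d\geq N+2\). For almost every \(F\in V_d(\C)\), if the entire curves of \(\PP^N\setminus H_F\) are Zariski dense, then there is a flat curve of type \((N,d)\).
\end{theorem}

We require that the coefficients of \(F\) be algebraically independent over \(\kk\), and that \(F\) satisfy Proposition~\ref{prop: sard} below for each of the countably many choices of its data.

\subsection{The foliation}\label{sse: foliation}
By density, there are non-constant entire maps \(\xi_\nu\colon\C\to\C^{N+1}\) with \(F(\xi_\nu)=1\), such that each non-zero form over \(\kk(F)\) vanishes on only finitely many \(\xi_\nu\). We compose them with the exponential, so that their characteristic functions grow at least linearly. We choose the origin so that no differential polynomial in \(\xi_\nu\) over \(\kk[F]\) vanishes there, unless it vanishes identically.

Fix a non-principal ultrafilter on the indices \(\nu\); all limits in \(\nu\) are taken along it. Let \(\cA_0=\kk[F,\delta^i\xi]\), where \(\delta=d/dz\). The elements which vanish identically on almost all \(\xi_\nu\) form a prime differential ideal. Let \(K_0\) be the fraction field of the quotient, and let \(x=[\xi]\). Then \((F,x)\) is generic over \(\kk\), and \(\delta x\neq0\).

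The \(K_0[\delta]\)-module \(\Omega_{K_0/\kk}\) is finitely generated. So its torsion submodule \(\cP'\) is finite-dimensional, and the quotient by it is free. Let \(\cP_0=\{\eta\in\cP':\eta(\delta)=0\}\). It is stable under \(\delta\) and contains \(dF\).

The system \(\cP_0\) is integrable. Indeed, the classes of the forms \(d\eta\), for \(\eta\in\cP'\), span a finite-dimensional \(\delta\)-stable subspace of \(\bigwedge^2(\Omega_{K_0/\kk}/\cP')\). Its support in \(\Omega_{K_0/\kk}/\cP'\) is finite-dimensional and \(\delta\)-stable, hence zero. For \(\eta\in\cP_0\) we also have \(\iota_\delta d\eta=\delta\eta\in\cP_0\).

We can thus choose an affine \(\kk\)-variety \(X\) with \(\kk(F,x)\subset\kk(X)\subset K_0\), and \'etale coordinates \(u_1,\dots,u_w,y_1,\dots,y_q\) on it, such that \(\cP_0\) has a basis
\[
\eta_i=dy_i-\sum_aA_{ia}\,du_a,\qquad A_{ia}\in\kk[X].
\]
Here \(w\geq1\), and \(y_1,\dots,y_m\) are the coefficients of \(F\). The vector fields \(\nabla_a=\partial_{u_a}+\sum_iA_{ia}\partial_{y_i}\) commute, and define a foliation on \(X\). Write generators \(t\) of \(\kk[X]\) as fractions of elements of \(\cA_0\), with a common denominator \(\Delta\).

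A \textsl{section} through \(p\in X(\C)\) is a formal map \(p(\tau)\), in variables \(\tau_1,\dots,\tau_m\), which lies over \(F+\tau\) and satisfies \(p(0)=p\). The leaves through \(p(\tau)\) are graphs \(y=Y(u,\tau)\). For a multi-index \(\alpha\), put
\[
J_\alpha(\tau)=(\partial_\tau^\alpha Y)\big(u(p(\tau)),\tau\big),
\]
so that \(J_0=y\). This is a polynomial in \(p(\tau)\) and its derivatives. Differentiating the equations of the leaves extends the \(\nabla_a\) to commuting derivations of \(\kk[X][J_\alpha]\). The contact forms
\[
\eta_\alpha=dJ_\alpha-\sum_a(\nabla_aJ_\alpha)\,du_a
\]
satisfy \(\eta_\alpha(\partial_{\tau_e})=J_{\alpha+e}\) along every section. The equations \(\eta_\alpha(\delta)=0\) are the \textsl{variational equations}.

\subsection{Jacobi fields}
Fix an integer \(n\), an affine \(\kk\)-variety \(X'\to X\), and a finite subset \(\cC\) of \(\kk[X'][J_\alpha:|\alpha|\leq n]\) containing the coordinates \(t\). Sections of \(X'\) are defined as above, and may be truncated at order \(2n\).

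\begin{proposition}\label{prop: sard}
There is \(C\) such that, for almost every \(F\) and all large \(D\), the following holds. For every \(p_0\in X(\C)\) over \(F\), there are polynomials \(P_i(\tau;u,y_i)\), \(1\leq i\leq q\), of degree \(\leq D\) in \((u,y_i)\) and formal in \(\tau\), such that:
\begin{enumerate}
\item \(P_i(0;\cdot)\) is non-zero, and vanishes to order \(\geq D^{1+1/w}/C\) at \(p_0\) along the leaf;
\item every point of \(X'(\C)\) over \(F\) lies on a section along which
\[
|\partial^\alpha_\tau c(0)|\leq D^C|c(0)|\qquad(|\alpha|\leq n),
\]
whenever \(c\) is an element of \(\cC\), a coefficient of some \(P_i\), or a function \(\nabla^\beta\partial_{y_i}^sP_i\) with \(|\beta|\leq D^2\).
\end{enumerate}
\end{proposition}

This is proved in Appendix~\ref{app: sard}. We call the sections in (2) \textsl{tame}.

Suppose that \(\kk(X')\subset K_0\). Fix \(\xi=\xi_\nu\), with \(\nu\) such that \(\xi\) defines a meromorphic curve \(\gamma\) in \(X'\) whose image in \(X\) is tangent to the foliation. Constants may now depend on all these data. Let \(0<\eta<1\), and let \(\Theta\) be the mean of \(\log|\xi|\) on the circle \(|z|=r\). By Borel's growth lemma and the Poisson formula, there are arbitrarily large \(r\) such that
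\begin{equation}\label{eq: radius}
r\leq C\Theta,\qquad \log|\xi|\leq C\Theta^{1+\eta}\ \text{ on }|z|\leq r+4/\Theta .
\end{equation}

\begin{proposition}\label{prop: jacobi}
There are integers \(e_\alpha\), depending only on \(X\) and \(\alpha\), with the following property. For large \(r\) as in \eqref{eq: radius}, there are holomorphic functions \(\hat J_\alpha\), \(0<|\alpha|\leq n\), on \(|z|<r+1/\Theta\) such that, at distance \(\geq e^{-\Theta^3}\) from the zeros of \(\Delta\):
\begin{enumerate}
\item for all but finitely many \(z\), some section through \(\gamma(z)\) satisfies \(|\partial^\alpha_\tau c(0)|\leq\Theta^C|c(0)|\) for \(c\in\cC\) and \(|\alpha|\leq n\), and \(|\hat J_\alpha(z)-\Delta(z)^{e_\alpha}J_\alpha(0)|\leq e^{-\Theta^3}\);
\item the functions \(\hat J_\alpha/\Delta^{e_\alpha}\) satisfy the variational equations, cleared of denominators, up to \(e^{-\Theta^3}\).
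\end{enumerate}
\end{proposition}

\begin{proof}
Let \(\mathcal{U}\) be the set of points of \(|z|\leq r+2/\Theta\) at distance \(\geq e^{-\Theta^4}\) from the zeros of \(\Delta\). There are at most \(\Theta^C\) such zeros. So on \(\mathcal{U}\) we have \(|\Delta|^{-1}\leq e^B\) and \(|t|\leq e^B\), where \(B\) is an integer comparable to a large fixed power of \(\Theta\). Put
\[
D=B^{6w},\qquad H=B^3D,\qquad\eps=e^{-B^3/4}.
\]
Apply Proposition~\ref{prop: sard} with \(p_0\) the image of \(\gamma(0)\). Normalize each \(P_i(0;\cdot)\) to have largest coefficient \(1\).

\emph{Step 1: the \(P_i\) are small along the leaf.} The function \((\nabla^\beta P_i)(0;\gamma(z))\) vanishes to order at least \(B^6D/C-|\beta|\) at \(z=0\). For \(|\beta|\leq H\), its product with \(\Delta^{CH}\) is holomorphic and bounded by \(e^{CHB}\) on \(|z|\leq r+3/\Theta\). By the Schwarz lemma, the function is at most \(e^{-H}\) on \(\mathcal{U}\).

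Fix a general \(z_0\in\mathcal{U}\), and put \(u_0=u(\gamma(z_0))\). The vector fields \(\nabla_a\) are polynomial. So the leaf through \(\gamma(z_0)\) is a graph \(y=Y(u)\) over \(|u-u_0|\leq8\rho\), where \(\rho=e^{-CB}\). We take \(\rho\) so small that \(\rho|\partial_yA|\) is small on this graph. Taylor's formula gives \(|P_i(0;u,Y_i(u))|\leq e^{-H/2}\) for \(|u-u_0|\leq\rho\).

\emph{Step 2: nearby tame sections define almost the same leaves.} Let \(p(\tau)\) be a tame section through a point of this graph with \(|u(p)-u_0|\leq\rho/D^3\). Let \(Y(u,\tau)\) be its family of leaves. Fix \(i\), and put
\[
\Pi_p(\tau;u,v)=P_i\big(\tau;u,Y_i(u,\tau)+v\big).
\]
The function \(\Pi=\Pi_p(0;\cdot)\) does not depend on \(p\). Let \(\|\cdot\|\) be the supremum norm on \(|u-u_0|\leq\rho\), \(|v|\leq\eps\). In the coordinates \((u,y_i)\), this region contains a polydisc of radius \(\eps e^{-CB}\). Hence \(\|\Pi\|\geq e^{-H/4-CDB}\). By Step 1, it follows that
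\begin{equation}\label{eq: lower}
\|\partial_v\Pi\|\geq\|\Pi\|/2\eps .
\end{equation}

The Taylor coefficients of \(\Pi_p\) at \((u(p(\tau)),0)\) are the \(\nabla^\beta\partial_{y_i}^sP_i/\beta!s!\), evaluated along the section. The terms with \(|\beta|>D^2\) contribute at most \(2^{-D^2}e^{CDB}\) to \(\Pi_p\) and to its \(\tau\)-derivatives of order \(\leq n\). On polynomials of degree \(O(D^2)\), the norm \(\|\cdot\|\) and the weighted sum of the moduli of the Taylor coefficients at \((u(p),0)\) agree up to a factor \(D^C\). Tameness therefore gives
\begin{equation}\label{eq: upper}
\|\partial_\tau^\alpha\Pi_p(0;\cdot)\|\leq e^{CB}\|\Pi\|\qquad(|\alpha|\leq n).
\end{equation}

Let \(p'(\tau)\) be a second such section, with leaves \(Y'\), and write \(Y'-Y=\sum W_\alpha(u)\tau^\alpha\). We show by induction on \(|\alpha|\leq n\) that \(|W_\alpha|\leq e^{CB}\eps\) for \(|u-u_0|\leq\rho\). Expand the identity
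\[
\Pi_{p'}(\tau;u,v)=\Pi_p(\tau;u,v+Y_i'-Y_i).
\]
Each derivative in \(v\) costs at most a factor \(D/\eps\). So \eqref{eq: upper} and the induction hypothesis give \(\|W_{\alpha,i}\,\partial_v\Pi\|\leq e^{CB}\|\Pi\|\). By \eqref{eq: lower}, each component of \(W_\alpha\) is at most \(e^{CB}\eps\) at some point. On the other hand, \(\partial_uW_\alpha=(\partial_yA)W_\alpha+O(e^{CB}\eps)\). By the choice of \(\rho\), the bound holds at all points.

\emph{Step 3: gluing.} Let \(J_\alpha(z)\) be given by any tame section through \(\gamma(z)\). By Step 2, on a disc of radius \(e^{-CB}\) around \(z_0\), it lies within \(e^{-B^2}\) of a holomorphic solution of the variational equations. Since the coordinates \(t\) belong to \(\cC\), there are integers \(e_\alpha\) and \(C_\alpha\), depending only on \(X\) and \(\alpha\), such that
\begin{equation}\label{eq: size}
|\Delta^{e_\alpha}J_\alpha|\leq\Theta^C\Big(1+\max_{i\leq C_\alpha}|\delta^i\xi|\Big)^{C_\alpha}\leq e^{C\Theta^2}.
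\end{equation}
Multiply the local solutions by \(\Delta^{e_\alpha}\), glue them with a partition of unity, and cut off at distance \(2e^{-\Theta^4}\) from the zeros of \(\Delta\). The \(\bar\partial\) of the result is the sum of two terms. One has \(C^1\)-norm at most \(e^{CB-B^2}\). The other is supported near the zeros, and has mass at most \(e^{C\Theta^2-\Theta^4}\). Subtracting their Cauchy transforms gives \(\hat J_\alpha\). At the points considered, the correction and its first derivatives are at most \(e^{-\Theta^4/2}\).
\end{proof}

\subsection{Choice of a domain}\label{sse: domain}
The \(\hat J_\alpha\) may satisfy further algebraic relations approximately. We pass to a domain on which every relation either holds very accurately or clearly fails.

Enumerate the polynomial ring \(\cA=\cA_0[\delta^i\hat J_\alpha]\). Let \(n\), \(X'\) and \(\cC\) grow slowly with \(\nu\), so that \(\cC\) exhausts \(K_0[J_\alpha]\) and Proposition~\ref{prop: jacobi} applies to \(\xi_\nu\). Let \(\cA_\nu\) be finite sets which exhaust \(\cA\) and involve only the \(\hat J_\alpha\) with \(|\alpha|\leq n\). We view their elements as holomorphic functions. Put
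\[
M=|\cA_\nu|+1,\qquad\theta=1/(10M),\qquad\eta=\theta/100 .
\]
We choose \(\Theta\) last, as large as we need in terms of \(\nu\). As before, \(C\) may depend on \(\nu\).

We use two classical estimates. The first is Beurling's \cite{GM}. In a simply connected domain, Brownian motion from \(z_0\) comes within \(\rho\) of a boundary point \(\zeta\), before it exits, with probability \(O(\sqrt{\rho/|z_0-\zeta|})\). It travels a distance \(R\) with probability \(O(\sqrt{|z_0-\zeta|/R})\).

The second follows from the Poisson--Jensen formula. Suppose that \(a\in\cA_\nu\) satisfies \(|a|\geq e^{-\Theta}\) somewhere on \(|z|\leq r\). Then \(a\) has at most \(\Theta^{C_1}\) zeros in \(|z|\leq r+1/2\Theta\), and on \(|z|\leq r\) we have
\begin{equation}\label{eq: logder}
|\delta a/a|\leq\Theta^{C_1}\big(1+1/\dist(z,a^{-1}(0))\big).
\end{equation}
Here \(C_1\) is an absolute constant.

Let \(C_0\) be a much larger absolute constant, and put
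\[
\psi(z)=\log\max\{|\xi(z')|:|z'-z|\leq\Theta^{-C_0}\}.
\]
This function is subharmonic. It is bounded below, because \(F(\xi)=1\). By \eqref{eq: size} and Cauchy's estimates, every \(a\in\cA_\nu\) satisfies
\begin{equation}\label{eq: psi}
\log|a|\leq C(\psi(z)+\log\Theta)\quad\text{on the disc of radius \(\Theta^{-C_0}/4\) around }z.
\end{equation}

\begin{lemma}\label{lemma: domain}
There are a number \(T_*\in[\Theta^\theta,\Theta^{1/2}]\), a subset \(\cW\subset\cA_\nu\), a simply connected domain \(\Omega\subset\{|z|<r\}\) and a point \(z_0\in\Omega\), with harmonic measure \(\omega\), such that:
\begin{enumerate}
\item \(\psi\leq T_*\) on \(\Omega\), and \(T:=\int\log|\xi|\,d\omega\geq T_*\Theta^{-2\eta}\);
\item \(\big|\log|a(z_0)|\big|\leq T_*\Theta^{-\theta/3}\) for \(a\in\cW\);
\item \(\log|a|\leq-T_*\Theta^{\theta/3}\) on \(\Omega\) for \(a\notin\cW\);
\item \(\cW\) contains every element of \(\cA_\nu\cap\cA_0\) which is not identically zero;
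\item \(\dist(z_0,\partial\Omega)\geq\Theta^{-C}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(T_i=\Theta^{(i+1)\theta}\) for \(0\leq i\leq M\). Run Brownian motion from \(0\), stopped on \(|z|=r\), and let \(\sigma_i\) be the first time at which \(\psi=T_i\). By \eqref{eq: radius}, the time \(\sigma_M\) is reached with probability \(\geq\Theta^{-\eta}/C\). Let \(\cW_i\) be the set of \(a\in\cA_\nu\) such that \(\log|a|\geq-T_i\Theta^{\theta/3}\) at some time \(\leq\sigma_i\).

We discard two events of probability \(O(\Theta^{-\theta/3})\). First, \(\log|a|\) is a local martingale, bounded above by \(CT_i\) until \(\sigma_i\). So we may assume that \(\log|a|\geq-T_i\Theta^{2\theta/3}\) at time \(\sigma_i\), for all \(a\in\cW_i\). Second, by Beurling's estimate, we may assume that at each time \(\sigma_i\) the path is at distance \(\geq\Theta^{-C_0/2}\) from the zeros of the coordinates of \(\xi\). Then \(\log|\xi|\geq T_i-1\) at that time, by \eqref{eq: logder}.

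The sets \(\cW_i\) increase, so every remaining path has an index \(i\) with \(\cW_{i-1}=\cW_i\). Fix \(i\) and \(\cW\) such that \(\cW_{i-1}=\cW_i=\cW\) with probability \(\geq\Theta^{-\eta}/C\). By the Markov property, there is a position \(z_0\) at time \(\sigma_{i-1}\) from which this event has probability \(\geq\Theta^{-\eta}/C\). Put \(T_*=T_i\), and let \(\Omega\) be the component of \(z_0\) in the set
\[
\big\{|z|<r,\quad\psi<T_*,\quad\log|a|<-T_*\Theta^{\theta/3}\text{ for all }a\notin\cW\big\}.
\]
It is simply connected by the maximum principle, and (1)--(4) hold. By the three circles theorem, \(\psi\leq T_{i-1}+1\) within distance \(\Theta^{-C_0-2}\) of \(z_0\). So Beurling's estimate gives (5).
\end{proof}

By (5), Beurling's estimate and \eqref{eq: logder}, we have
\begin{equation}\label{eq: outer}
\int\log^+|\delta a/a|\,d\omega=o(T)\qquad(a\in\cW).
\end{equation}
Together with \eqref{eq: size}, this gives, for each \(a\in\cA\), a constant \(C_a\) independent of \(\nu\) such that
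\begin{equation}\label{eq: finite}
\int\log^+|a|\,d\omega\leq(C_a+o(1))T .
\end{equation}

We now remove the zeros. Let \(c=\prod_{a\in\cW}a\), and let \(b\) lie between \(T_*\Theta^{\theta/20}\) and \(T_*\Theta^{\theta/4}\). Let \(\Omega'\) be the component of \(z_0\) in \(\Omega\cap\{|c|>e^{-b}\}\), and let \(\omega'\) be its harmonic measure at \(z_0\). Call \(\partial\Omega'\cap\Omega\) the \textsl{inner boundary}. As \(\log|c|\) is harmonic on \(\Omega'\), the inner boundary has mass \(\leq CT/b\). By \eqref{eq: psi}, every \(a\in\cW\) satisfies \(\big|\log|a|\big|\leq2b\) on \(\Omega'\). We write \(g^\#\) for the spherical derivative of \(g\).

\begin{lemma}\label{lemma: taut}
We can choose \(b\) so that the integral of \(\log^+(a/a')^\#\) against \(\omega'\) over the inner boundary is \(o(T)\), whenever \(a\), \(a'\) and \(a-a'\) lie in \(\cW\).
\end{lemma}

\begin{proof}
Put \(g=a/a'\), and fix a small \(\eps>0\). Call a point \(z\) of the inner boundary \textsl{bad} if two zeros of \(c\), at mutual distance \(\geq e^{-10b}\), lie within \(e^{-\eps b}\) of \(z\). At any point of the inner boundary, \(\log^+g^\#\leq5b\), and the distance to the zeros of \(c\) is at least \(e^{-2b}\).

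Suppose that \(z\) is not bad. Then either \(g\) omits \(0,1,\infty\) on a disc of radius \(e^{-\eps b}/C\) around \(z\), or \(z\) lies well inside an annulus with radii \(e^{-9b}\) and \(e^{-\eps b}/2\) on which \(g\) omits these values. In the second case we argue as in the proof of the big Picard theorem. The images of the boundary circles of a slightly smaller annulus have small diameter. By the argument principle, \(g\) is bounded on that annulus after a rotation of the sphere. Its Laurent expansion gives \(g^\#(z)\leq Ce^{\eps b}\). Montel's theorem gives the same bound in the first case. So the points which are not bad contribute at most \(C\eps T\).

Now let \(b\) run through a geometric sequence \((b_l)\) of ratio \(20/\eps\). Choose an increasing chain of maximal separated sets of zeros of \(c\), at the scales \(3e^{-\eps b_l}\) and \(e^{-10b_l}/3\). Let \(\mathcal{Z}_l\) be the set of zeros added between these two scales. The \(\mathcal{Z}_l\) are disjoint, and a bad point for \(b_l\) lies within \(2e^{-\eps b_l}\) of \(\mathcal{Z}_l\).

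Let \(G\) be the Green function of \(\Omega\) with pole \(z_0\). The probability of coming within \(2e^{-\eps b_l}\) of a zero \(\zeta\) is at most
\[
\frac{C\,G(\zeta)}{\eps b_l}+\Theta^Ce^{-\eps b_l/4}.
\]
The second term covers, by Beurling's estimate, the zeros within \(e^{-\eps b_l/2}\) of \(\partial\Omega\). By Jensen's formula and \eqref{eq: finite}, \(\sum G(\zeta)\leq CT\). So the contributions of the bad points, summed over \(l\), are at most \(CT/\eps\). The number of available indices \(l\) tends to infinity with \(\Theta\). It remains to choose \(\eps\) small, then \(\Theta\) large, and then the best index \(l\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm: transfer}}
\subsubsection*{The field}
Let \(\mathfrak{p}\) be the set of \(a\in\cA\) which lie outside \(\cW\) for almost all \(\nu\). By Lemma~\ref{lemma: domain}, the limit of \(T^{-1}\log|a(z_0)|\) is \(-\infty\) for \(a\in\mathfrak{p}\) and \(0\) otherwise. So \(\mathfrak{p}\) is a prime ideal. It is stable under \(\delta\), by (3), (5) and Cauchy's estimate. Let \(K\) be the fraction field of \(\cA/\mathfrak{p}\). It contains \(K_0\), by (4).

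By Proposition~\ref{prop: jacobi}, the elements \(J_\alpha=\hat J_\alpha/\Delta^{e_\alpha}\) satisfy the variational equations in \(K\). Hence \(K=K_0(J_\alpha)\), and \(K\) is differentially algebraic over \(K_0\).

\subsubsection*{The degree}
Represent the elements of \(K\) by fractions. On \(\Omega'\), a non-zero element has modulus \(e^{O(b)}\). An element of \(\mathfrak{p}\) is \textsl{negligible}, in the sense that it is smaller than \(e^{-Rb}\) for every fixed \(R\). So every identity in \(K\) holds on \(\Omega'\) up to a negligible error, and the usual inequalities between Weil functions hold there.

If a base point free line bundle \(L\) on a model defines the map \((a_0:\dots:a_l)\), put
\[
\deg L=\lim\frac1T\int\log\max_i|a_i|\,d\omega' .
\]
For \(a\notin\mathfrak{p}\), we have \(\int\log|a|\,d\omega'=\log|a(z_0)|=o(T)\). Hence \(\deg L\) is well defined, and it is finite by \eqref{eq: finite}. It extends additively to all line bundles, and it is non-negative on effective divisors. A linear map \(u\) of bundles is a morphism as soon as \(\int\log^+\|u\|\,d\omega'=o(T)\), since this integral computes the degree of its polar divisor.

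The form \(F\) is small. The inner boundary has mass \(\leq CT/b=o(T/T_*)\), so \(\int\log|\xi|\,d\omega'\) is equivalent to \(T\). Thus \(\deg x^*\cO(1)=1\).

\subsubsection*{The derivation}
Fix a model \(Z\). There are finitely many \(g\in K\) such that the norm of \(\delta\) in \(T_Z\) is bounded, up to a constant, both by \(\max|\delta g/g|\) and by \(|\xi|^C\max g^\#\). We use the first bound and \eqref{eq: outer} on \(\partial\Omega\), and the second bound and Lemma~\ref{lemma: taut} on the inner boundary. This shows that \(\delta\) is bounded.

If \(\delta g=0\) in \(K\), then the quadratic variation of \(g\) along Brownian motion in \(\Omega'\) has negligible expectation. So \(\int|g-g(z_0)|^2\,d\omega'\) is negligible, and \(g\) is small.

\subsubsection*{Surjectivity}
Let \(\cP\subset\Omega_{K/\kk}\) be spanned by the components of the contact forms \(\eta_\alpha\). It is a torsion submodule, its elements annihilate \(\delta\), and it contains \(\cP_0\). Moreover \(\Omega_{K/\kk}=\cP+K\otimes\Omega_{K_0/\kk}\). Since \(\Omega_{K_0/\kk}/\cP'\) is free, \(\cP\) contains every torsion form which annihilates \(\delta\).

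Fix \(1\leq e\leq m\). For almost every \(z\in\partial\Omega'\), take the section given by Proposition~\ref{prop: jacobi}(1), and send \(a\in K_0[J_\alpha]\) to \(\partial_{\tau_e}a(0)\). This operation satisfies the Leibniz rule, and its value is at most \(\Theta^C|a(0)|\). So it is negligible on the kernel of \(K_0[J_\alpha]\to K\), and it defines an evaluation of \(\Omega_{K/\kk}\) up to negligible errors. This evaluation sends \(\eta_\alpha\) to \(J_{\alpha+e}(z)\), and it has norm \(\leq\Theta^C\) on each \(\Omega_Z\). Consequently, \(\eta_\alpha\mapsto J_{\alpha+e}\) is a well-defined \(K\)-linear form \(\chi_e\) on \(\cP\), and it is a morphism on \(\cP\cap\Omega_Z\) for every \(Z\). We have \(\chi_e(dF_{e'})=\delta_{ee'}\).

Let \(E\subset\Omega_Z\) be the annihilator of \(T_Z^{\geq0}\). All its non-zero quotients have positive degree, so every morphism \(E\to\cO\) vanishes. In particular, \(E\) annihilates \(\delta\). By Proposition~\ref{prop: torsion}, \(E\subset\cP\). So all the \(\chi_e\) vanish on \(E\), and \(E\) contains no non-zero combination of the \(dF_e\). Thus \(T_Z^{\geq0}\) surjects onto \(V_d(K)\) for every \(Z\), and so does \(\cD\). We have constructed a flat curve. \qed

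\appendix

\section{An inequality on jet spaces}\label{app: jets}
We prove Proposition~\ref{prop: jets}. The jets of \(\delta\) may lie in a very singular subvariety of the jet space. We therefore construct jet differentials on the smooth variety \(Z\), and study their leading terms along this subvariety.

Let \(n=\dim Z\), and let \(t_1,\dots,t_n\) be a transcendence basis of \(\kk(Z)\). Let \(a\) be the differential transcendence degree of \(K\), and put \(q=n-a\). Fix a small rational \(\eps>0\) and a large integer \(j_0\), depending only on \(Z\), \(E\) and \(U\). We let \(r\to\infty\) and put \(m=r^3\). Let \(\ell\) be an integer such that \(\eps\ell\) is an integer and \(\ell\sim m\log r/(nr)\).

\subsubsection*{Random monomials}
Consider variables \(\zeta_{ij}\) of weight \(j\), for \(1\leq i\leq n\) and \(1\leq j\leq r\). Let \(N_m\) be the number of monomials \(\zeta^\mu\) of weight \(\leq m\), and pick one uniformly. Compare lattice points with the volume of a simplex. Up to a bounded density and an error of at most \(1\) in each exponent, we find
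\[
\mu_{ij}=(1+o(1))\,\frac{m\,e_{ij}}{j\,\Sigma}.
\]
Here the \(e_{ij}\) are independent exponential variables, and \(\Sigma\) is the sum of these and of one more such variable.

Hence each row sum \(\mu_i=\sum_j\mu_{ij}\) satisfies \(\mu_i/\ell\to1\) in every \(L^p\), and the variables with \(j\leq j_0\) contribute \(o(\ell)\). These are Demailly's estimates \cite{Dem}. We also need the fact that \emph{lower} deviations are very rare. For every \(s>0\),
\[
\mathbb{E}\exp\Big(-s\sum_{j>j_0}e_{ij}/j\Big)=\prod_{j_0<j\leq r}(1+s/j)^{-1}=O(r^{-s}).
\]
Since \(\Sigma\) concentrates exponentially around \(nr\), we get, for every \(s\),
\begin{equation}\label{eq: rare}
\mathbb{P}\Big(\sum_{j>j_0}\mu_{ij}<(1-\eps)\ell\Big)=O(r^{-s}).
\end{equation}

\subsubsection*{Sections}
Let \(\mathcal{E}\) be the bundle of logarithmic jet differentials on \(Z\) of order \(r\) and weight \(\leq m\). Generically, its elements are polynomials in the \(\zeta_{ij}=\delta^jt_i\). Order these variables by \((j,i)\), and order monomials lexicographically.

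On a modification \(Z'\) of \(Z\), the flag spanned by the \(dt_i\) is a flag of subbundles of the pull-back of \(\Omega_Z\), with quotients \(L_i\). The pull-back of \(\mathcal{E}\) is then filtered by leading monomials, with graded pieces \(\sum\mu_iL_i\). Let \(A\) be ample on \(Z'\), and put \(\mathcal{L}=\ell(\eps A-\det\Omega_Z)\).

Call a monomial \textsl{typical} if \(|\mu_i-\ell|\leq\eps'\ell\) and \(\sum_{j\leq j_0}\mu_{ij}\leq\eps'\ell\) for all \(i\), where \(\eps'\) is much smaller than \(\eps\). For a typical monomial, \(\sum\mu_iL_i+\mathcal{L}\) has \(h^1=0\) and \(h^0\geq\ell^n/C\). For any monomial, \(h^1\leq C(\ell+\sum\mu_i)^n\). So the sum of all the \(h^1\) is \(o(N_m\ell^n)\). Hence \(H^0(Z',\mathcal{E}\otimes\mathcal{L})\) has a subspace \(\mathcal{S}\) of dimension \(\geq N_m\) whose non-zero elements all have a typical leading monomial.

\subsubsection*{Order of vanishing}
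The derivation \(\delta\) defines a \(K\)-point of the generic fibre of the jet space. Let \(\ord P\) be the order of \(P\in\mathcal{S}\) at this point. Write \(P=c\,\zeta^\mu+\dots\) as a polynomial in its largest variable \(\zeta\). Then \(\ord P\leq\mu+\ord c\). If the value of \(\zeta\) is transcendental over \(\kk(Z)\) and the values of the smaller variables, then \(\ord P\leq\ord c\). For \(j>j_0\), this transcendence holds outside \(q\) fixed rows. By induction,
\begin{equation}\label{eq: order}
\ord P\leq(q+2n\eps)\ell .
\end{equation}

\subsubsection*{Initial monomials}
Let \(\cR\) be the kernel of \(K[\delta]\otimes\Omega_Z\to\Omega_{K/\kk}\), and let \(\bar\cR\) be its image modulo the terms of order \(0\). Let \(P^\flat\) be the lowest homogeneous part of the Taylor expansion of \(P\). It lies in \(\Sym\bar\cR\), because the partial derivatives of \(P\) of order \(\ord P-1\) vanish in \(K\).

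Choose a basis \(\eta_1,\dots,\eta_n\) of \(\Omega_Z\) adapted to the three blocks given by \(E\subset U\subset\Omega_Z\). In the first two blocks, put the kernels of \(E\to Q(E)\) and \(U/E\to Q(U/E)\) first. Let \(\Lambda_i\) be the line quotients of the resulting flag. Let \(\mathcal{I}\) consist of the indices of these two kernels and of the third block. Since \(K[\delta]U\) has rank \(a\), we have \(|\mathcal{I}|=q\), and
\[
\deg Q(E)+\deg Q(U/E)=\deg\Omega_Z-\sum_{i\in\mathcal{I}}\deg\Lambda_i .
\]

Order the variables \(\delta^j\eta_i\), \(j\geq1\), by block, then by \(j\), then by \(i\). By the definition of \(Q(E)\) and \(Q(U/E)\), the largest variable of an element of \(\bar\cR\) has \(i\in\mathcal{I}\) or \(j\leq j_0\). So the lexicographically largest monomial of \(P^\flat\) involves only such variables. Let \((\nu_{ij})\) be its exponents.

As \(\delta\) is bounded, its jet is regular outside a divisor of degree \(0\), and so are the derivatives of the transition matrices of the flag. Thus the coefficient of this monomial is a non-zero morphism \(\mathcal{L}^{-1}\to\bigotimes\Lambda_i^{\nu_{ij}}\). Therefore
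\begin{equation}\label{eq: symbol}
\ell(\deg\Omega_Z-\eps\deg A)\leq\sum_{i,j}\nu_{ij}\deg\Lambda_i .
\end{equation}

\subsubsection*{Counting}
Consider the differential field generated by \(\kk(Z)\) and the coefficients of the \(\eta_i\). It has the form \(\mathrm{Frac}(R)(z_{ij})\), where \(R\) is a finitely generated \(\kk\)-algebra and the \(z_{ij}\), for \(i\leq a\) and \(j\geq1\), are independent variables. We may arrange that \(\delta z_{ij}=z_{i,j+1}\) and \(\delta R\subset R+\sum Rz_{i1}\), and that \(R\) contains any given finite set of elements of its fraction field. Give \(z_{ij}\) the weight \(j\). Then the \(j\)-th derivative of a fixed element of \(R\) has weight \(\leq j\), and degree \(O(j)\) in the generators of \(R\).

The coefficients of \(P\in\mathcal{S}\) have poles of order \(O(m)\) along a fixed divisor. So the coefficient of the monomial \(\nu\) in \(P^\flat\) is a polynomial in the \(z_{ij}\), \(j\leq r\), of weight \(\leq m-\sum j\nu_{ij}\) and of degree \(O(m)\) in the generators of \(R\).

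Filter \(\mathcal{S}\) by \(\ord P\) and \(\nu\). Each graded piece embeds in the corresponding space of coefficients. There are \(q\) rows of variables \(\delta^j\eta_i\) with \(i\in\mathcal{I}\), and \(a\) rows of variables \(z_{ij}\), that is, \(n\) rows in all. The finitely many other variables and the generators of \(R\) contribute a factor \(r^{O(1)}\). By \eqref{eq: rare}, the pieces on which \(\sum_{j>j_0}\nu_{ij}<(1-\eps)\ell\) for some \(i\in\mathcal{I}\) have total dimension \(o(N_m)\).

Hence some \(P\in\mathcal{S}\) satisfies \(\sum_{j>j_0}\nu_{ij}\geq(1-\eps)\ell\) for all \(i\in\mathcal{I}\). By \eqref{eq: order}, its row sums are \(\ell+O(\eps\ell)\) for \(i\in\mathcal{I}\), and \(O(\eps\ell)\) otherwise. Now \eqref{eq: symbol} gives \(\deg Q(E)+\deg Q(U/E)\leq O(\eps)\), and we let \(\eps\to0\). \qed

\section{A quantitative Sard theorem}\label{app: sard}
We prove Proposition~\ref{prop: sard}. Call a semi-algebraic set or function \textsl{simple} if it is described by \(D^{O(1)}\) polynomials of degree \(D^{O(1)}\), in a number of variables independent of \(D\). By cylindrical decomposition \cite{BPR}, simplicity is preserved under quantifier elimination, semi-algebraic choice, and derivatives of bounded order. The bounds do not depend on the coefficients.

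\subsubsection*{An estimate in one variable}
Let \(h\) be a simple function on \([0,1]\). We claim that \(|h'|\leq R|h|\) outside a set of measure \(D^{O(1)}/R\). We may assume that \(h\) is real. It satisfies an equation \(\sum a_i(\tau)h^i=0\) of degree \(D^{O(1)}\), and the set \(\{|h'|>R|h|\}\) consists of \(D^{O(1)}\) intervals.

Take one of them, of length \(L\). It has a subinterval of length \(L/D^{O(1)}\), away from the complex roots of the \(a_i\), on which each non-zero \(|a_i|\) is constant up to a factor \(2\). There, two terms of the equation must be comparable. So \(\log|h|\) stays in a set of measure \(D^{O(1)}\), and \(RL\leq D^{O(1)}\). This proves the claim.

\subsubsection*{The polynomials}
The vanishing conditions in (1) are linear in \(P_i\), and for suitable \(C\) they are fewer than the unknowns. Their matrix \(A(p_0)\) has polynomial entries of degree \(D^{O(1)}\). Expand the adjugate of \(s+A^*A\) in powers of \(s\). Its lowest non-zero coefficient is a multiple of the orthogonal projection onto \(\ker A\). So there are \(D^{O(1)}\) candidates for the tuple \((P_i)\), each given by real polynomials in \(p_0\) of degree \(D^{O(1)}\), such that for every \(p_0\) one of them satisfies (1). Fix one candidate. We obtain \(P_i(\tau;\cdot)\) by substituting a jet \(p_0(\tau)\) of a map defined on \(\R^m\).

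\subsubsection*{The bad set}
Call \(F\) \textsl{bad} if there is a point \(p_0\) over \(F\) with the following property. For every \(2n\)-jet \(p_0(\tau)\) at \(p_0\), there is a point \(p\in X'(\C)\) over \(F\) through which no \(2n\)-jet of a section satisfies the inequalities in (2). The bad set is simple.

Restrict it to a real unit cube \(F_0+[0,1]^m\). Choose a simple map \(F\mapsto p_0(F)\) of witnesses. It is smooth almost everywhere, and its \(2n\)-jet is simple. For this jet, choose a simple map \(F\mapsto p(F)\) of witnesses. At almost every bad \(F\), the Taylor series of \(p\) is a section through \(p(F)\), so it violates one of the inequalities.

On the other hand, the \(D^{O(1)}\) functions \(c\) in (2), evaluated along \((p_0,p)\), are simple, and so are their derivatives of order \(\leq n\). Apply the estimate in one variable to each of them, along each axis. For \(C\) large, all the inequalities hold outside a set of measure \(D^{-C'}\), where \(C'\) is as large as we wish.

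We sum over the candidates and apply Fubini's theorem. In each bounded subset of \(V_d(\C)\), the forms which are bad for \(D\) have measure \(O(D^{-2})\). The Borel--Cantelli lemma finishes the proof. \qed

\end{document}
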